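\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Zygmund and Hausdorff--Young inequalities for the defocusing NLS equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nonlinear Fourier transform, or Birkhoff map, of the defocusing NLS equation on the circle satisfies Parseval's identity for potentials of any size. We show that two further classical estimates for Fourier series hold with the same uniformity. First, every $L^2$-solution obeys Zygmund's inequality $\|u\|_{L^4([0,1]\times\T)}\le C\|u(0)\|_{L^2}$ with an absolute constant. More precisely, for a solution of mass $M$ the integral of $|u|^4$ over $[0,T]\times\T$ equals $\kappa T$, with $M^2\le\kappa\le2M^2$, up to an error $CM^{3/2}\log^{1/2}(1+M)$. This error bound is independent of $T$ and optimal apart from the logarithm. Second, both the Birkhoff map and its inverse satisfy the Hausdorff--Young inequality with constant at most $4/\pi$.
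\end{abstract}

\section{Introduction}

We study the \emph{defocusing nonlinear Schr\"odinger equation}
\begin{equation}\label{nls}
  i\partial_tu=-\partial_x^2u+2|u|^2u,\qquad x\in\T=\R/\Z,
\end{equation}
on $L^2=L^2(\T,\C)$. We write $\langle u,w\rangle=\int_\T u\bar w\,dx$, and $\|\cdot\|_p$ for the norm of $L^p(\T)$. The mass and the Hamiltonian are
\[
  M=\int_\T|u|^2\,dx,\qquad H=\int_\T\bigl(|\partial_xu|^2+|u|^4\bigr)\,dx .
\]
Bourgain \cite{Bo} proved that \eqref{nls} is globally well posed in $L^2$, and that for every $T$ the solution depends continuously on $u(0)\in L^2$ as an element of $L^4([0,T]\times\T)$. These are the solutions considered below.

The equation is linearised by the \emph{Birkhoff map} $\Omega\colon L^2\to\ell^2(\Z,\C)$, a symplectic real analytic diffeomorphism \cite{GK}. The flow rotates each coordinate $\Omega_n$ at constant speed and thus preserves the \emph{actions} $I_n=|\Omega_n|^2$. Near the origin $\Omega$ is a perturbation of the Fourier transform, and Parseval's identity
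\begin{equation}\label{parseval}
  \sum_{n\in\Z}I_n=M
\end{equation}
holds on all of $L^2$. Molnar \cite{Mo} complemented \eqref{parseval} by two sided polynomial estimates of the integer Sobolev norms. We ask which inequalities for Fourier series beyond the Sobolev scale remain true, like \eqref{parseval}, \emph{with constants that do not depend on the size of $u$}.

For the dynamics, the basic inequality is due to Zygmund \cite{Zy},
\[
  \|e^{it\partial_x^2}u_0\|_{L^4([0,1]\times\T)}\le C\|u_0\|_2 .
\]
It underlies Bourgain's theory. For large $M$, however, a perturbative argument transfers it to \eqref{nls} only on time intervals of length $M^{-2}$, and iteration gives $\int_0^1\!\int_\T|u|^4\le CM^3$ in place of $CM^2$. In the focusing case the order $M^3$ is attained. Our main result is that in the defocusing case nothing is lost.

\begin{theorem}\label{t:zyg}
There is an absolute constant $C$ with the following property. For every $L^2$-solution $u$ of \eqref{nls} with mass $M$ there is a number $\kappa\in[M^2,2M^2]$, depending only on the actions, such that
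\begin{equation}\label{main}
  \Bigl|\int_0^T\!\!\int_\T|u|^4\,dx\,dt-\kappa T\Bigr|
  \le CM^{3/2}\log^{1/2}(1+M)\qquad\text{for all }T>0 .
\end{equation}
In particular, $\|u\|_{L^4([0,1]\times\T)}\le(2+C)^{1/4}\|u(0)\|_2$.
\end{theorem}

No smallness, smoothness or nonresonance is assumed. The exponent $3/2$ and both bounds for $\kappa$ are optimal, see Appendix~\ref{a:ex}.

\emph{Remark.} By rescaling the amplitude, Zygmund's inequality holds for $i\partial_tu=-\partial_x^2u+2\beta|u|^2u$ uniformly in the coupling $\beta\ge0$. By rescaling the period, a solution of \eqref{nls} of mass $\rho L$ on a circle of length $L$ satisfies
\[
  \frac1{TL}\int_0^T\!\!\int_0^L|u|^4\,dx\,dt
  \le2\rho^2+C\rho^{3/2}\,\frac LT\,\log^{1/2}(1+\rho L^2).
\]
So however concentrated the initial state is, the averaged potential energy is controlled by the density alone once $T$ exceeds the sound crossing time $L/\sqrt\rho$ by a logarithmic factor.

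Our second result concerns the transform itself.

\begin{theorem}\label{t:hy}
Let $1\le p\le2$, let $1/p+1/p'=1$, and put $c_p=(4/\pi)^{2/p-1}$. Then for all $u\in L^2$,
\[
  \textup{(i)}\quad\|\Omega(u)\|_{\ell^{p'}}\le c_p\|u\|_p,\qquad\qquad
  \textup{(ii)}\quad\|u\|_{p'}\le c_p\|\Omega(u)\|_{\ell^p}.
\]
\end{theorem}

Since the actions are conserved, (i) and (ii) bound Lebesgue norms of a solution from below and from above for all times. Both follow from an expansion in which the numbers $\sqrt{I_n}$ are linear Fourier coefficients.

\begin{theorem}\label{t:exp}
For every $u\in L^2$ there are functions $e_n$, $n\in\Z$, with
\[
  \|e_n\|_\infty\le4/\pi,\qquad
  \Bigl\|\sum_nc_ne_n\Bigr\|_2\le\|c\|_{\ell^2}\quad\text{for all }c\in\ell^2,
\]
such that $\langle u,e_n\rangle=\sqrt{I_n}$ and $u=\sum_n\sqrt{I_n}\,e_n$ in $L^2$.
\end{theorem}

The main step towards Theorem~\ref{t:zyg} is a global estimate of the differential of the action map $I=(I_n)_{n\in\Z}$. We write $d_uI_n(w)$ for the derivative of $I_n$ at $u$ in the direction $w$.

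\begin{theorem}\label{t:diff}
There is an absolute constant $C$ such that for all $u,w\in L^2$, with $M=\|u\|_2^2$,
\begin{align*}
  \textup{(i)}\quad&\sum_n|d_uI_n(u)|\le C(1+\sqrt M)\,M\log^{1/2}(2+M),\\
  \textup{(ii)}\quad&\sum_n|d_uI_n(w)|\le C(1+M)\|u\|_2\|w\|_2 .
\end{align*}
In particular, $I\colon L^2\to\ell^1$ is Lipschitz on balls, with a constant polynomial in the radius.
\end{theorem}

We do not know whether the logarithm in \eqref{main} can be removed for large $M$, or whether $c_p$ can be replaced by $1$.

\emph{Outline.} Since $\Omega$ is symplectic, the Liouville forms of $L^2$ and $\ell^2$ differ by the differential of a generating function $\Sigma$. Its derivative along the NLS flow is $\int|u|^4-\kappa$, and its derivative in the $n$th angle is $\frac12d_uI_n(u)-I_n$. Instead of following the flow from $u(0)$ to $u(T)$, we join these points on their invariant torus by turning each angle through at most $\pi$. This eliminates $T$, produces no small divisors, and reduces Theorem~\ref{t:zyg} to Theorem~\ref{t:diff}~(i).

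The gradient of $I_n$ is an integral of the Green's function of the Zakharov--Shabat system over the $n$th spectral gap. Direct bounds for this function grow exponentially with the size of $u$. We combine them with a weak type estimate, so that only their logarithm enters. Summability over the gaps comes from Plancherel's theorem for a damped Fourier integral. The points $x$ where eigenfunctions concentrate are controlled by an identity for the Schur functions of the system. The same identity yields Theorem~\ref{t:exp}.

\emph{Related results.} Global estimates of $\Omega$ in Sobolev norms are due to Korotyaev \cite{Ko05} for $H^1$ and to Molnar \cite{Mo} for all integer orders. Korotyaev and Kargaev \cite{KK10} compare the $\ell^p$-norms of gap lengths, heights and actions with one another. Smoothing and tameness properties of $\Omega$ are proved in \cite{KST,Ma}.

On the line, Planchon and Vega \cite{PV} bounded the $L^6$ space-time norm of $H^1$-solutions. Ifrim and Tataru \cite{IT} proved $\|u\|_{L^6(\R^2)}\le C\|u(0)\|_{L^2}$ for all data, by scaling from a small data theorem. On the circle, scaling changes the period and waves do not escape, and we know of no earlier Strichartz estimate for \eqref{nls} that is uniform in the mass. The ratio $\kappa/M^2$ is the kurtosis studied in integrable turbulence. The bound $\kappa/M^2\le2$ agrees with the sub-Gaussian statistics observed there in the defocusing regime \cite{RWOS}.

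For the scattering transform on the line, the Hausdorff--Young inequality for fixed $p<2$ follows from work of Christ and Kiselev \cite{CK}. Muscalu, Tao and Thiele \cite{MTT} asked for a constant uniform in $p$, and Suragan \cite{Su} recently obtained the constant $1$. His proof uses the positive kernel $-\log(1-z\bar\zeta)$ and interpolates a linear operator in which the potential is frozen. Both ideas have counterparts in Section~\ref{s:exp}. His orthonormal system is indexed by the factors of a transfer matrix, whereas our system is indexed by spectral gaps and also controls the inverse transform.

The diagonal case of Lemma~\ref{l:pick} is the Dirac version of a familiar identity from Johnson--Moser and Kotani theory \cite{JM,Kt}. Lemma~\ref{l:weak} uses the classical harmonic function proof of Kolmogorov's weak type theorem. The use of a Dirichlet integral in Appendix~\ref{a:kappa} is in the spirit of \cite{KK95}.

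\emph{Organisation of the paper.} Section~\ref{s:setup} lists the known results we use and introduces the Schur functions. Theorems~\ref{t:hy} and~\ref{t:exp} are proved in Section~\ref{s:exp}, Theorem~\ref{t:diff} in Section~\ref{s:diff}, and Theorem~\ref{t:zyg} in Section~\ref{s:zyg}. The appendices contain the upper bound for $\kappa$ and the examples. The notation $A\lesssim B$ means $A\le CB$ with an absolute constant $C$.

\section{Setup}\label{s:setup}

For $u\in L^2$ consider the Zakharov--Shabat system
\begin{equation}\label{zs}
  \psi'=\begin{pmatrix}-i\lambda&\bar u\\u&i\lambda\end{pmatrix}\psi .
\end{equation}
It arises from the eigenvalue equation in \cite{GK,Mo} by exchanging the two components, multiplying one of them by $i$, and replacing $\lambda$ by $-\lambda$. This only replaces the index $n$ by $-n$. Let $Y(x,y;\lambda)$ be the transfer matrix from $y$ to $x$, and let $\Delta(\lambda)=\operatorname{tr}Y(1,0;\lambda)$ be the discriminant.

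We use the following standard facts \cite{GK,KK95,KK10}. The zeros of $\Delta^2-4$ form a real sequence $\dots<\lambda_n^-\le\lambda_n^+<\lambda_{n+1}^-\le\dots$, listed with multiplicity. The \emph{gaps} are the possibly empty intervals $G_n=(\lambda_n^-,\lambda_n^+)$, with lengths $\gamma_n$, and the \emph{bands} are the intervals $[\lambda_n^+,\lambda_{n+1}^-]$. Define $v\ge0$ by $2\cosh v=|\Delta|$ on the gaps and $v=0$ on the bands. Then
\begin{equation}\label{action}
  I_n=\nu(G_n),\qquad d\nu=\frac2\pi\,v(\lambda)\,d\lambda,
\end{equation}
so $\nu(\R)=M$ by \eqref{parseval}. The \emph{quasimomentum}
\begin{equation}\label{quasi}
  F(z)=z+f(z),\qquad f(z)=\frac1\pi\int_\R\frac{v(\lambda)}{\lambda-z}\,d\lambda,
\end{equation}
satisfies $2\cos F=\Delta$ and, away from the gaps, depends analytically on $u$. It extends continuously from the upper half plane to $\R$. The extension equals $\pi n+iv$ on $G_n$ and maps $[\lambda_n^+,\lambda_{n+1}^-]$ homeomorphically onto $[\pi n,\pi(n+1)]$. Moreover, see \cite[Section 3]{KK10},
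\begin{equation}\label{vlow}
  v(\lambda)\ge\sqrt{(\lambda_n^+-\lambda)(\lambda-\lambda_n^-)}\quad\text{on }G_n,
  \qquad\text{and hence}\qquad\gamma_n\le2\sqrt{I_n}.
\end{equation}

Concerning the Birkhoff map we use the main theorem of \cite{GK}, written in complex coordinates. The map $\Omega$ is a real analytic diffeomorphism of $L^2$ onto $\ell^2$, and of each integer Sobolev space onto the corresponding weighted sequence space. It preserves the symplectic form $2\Im\langle\cdot,\cdot\rangle$ and satisfies $|\Omega_n|^2=I_n$. On $H^1$ the Hamiltonian is a real analytic function of the actions, so that
\[
  \Omega_n(u(t))=e^{-i\omega_nt}\,\Omega_n(u(0)),\qquad\omega_n=\partial H/\partial I_n .
\]
A potential with only finitely many nonzero actions is called \emph{finite gap}. Such a potential is smooth and satisfies Korotyaev's identity
\begin{equation}\label{ham}
  H=\sum_n(2\pi n)^2I_n+2M^2-\frac8{3\pi}\int_\R v^3\,d\lambda,
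\end{equation}
see \cite{Ko05,Ko09}, or the proof of the first lemma in \cite[Section 5]{Mo}.

For $z\in\C\setminus\R$ let $\psi\ne0$ be a solution of \eqref{zs} with $\lambda=z$ and $\psi(x+1)=e^{-iF(z)}\psi(x)$. Since $\Im F(z)\ne0$, it is unique up to a factor. Define the \emph{Schur function} $s_z$ on $\T$ and the function $k_z$ on $\R$ by
\[
  s_z(x)=\frac{\psi_2(x)}{\psi_1(x)},\qquad k_z(\lambda)=\frac1{2i(\lambda-z)} .
\]

\begin{lemma}\label{l:schur}
We have $|s_z|<1$ and
\begin{equation}\label{ric}
  s_z'=2izs_z+u-\bar us_z^2,\qquad\int_\T\bar us_z\,dx=\int_\R k_z\,d\nu .
\end{equation}
If $\eta=|\Im z|\ge1$, then $|s_z|\le2\sqrt{M/\eta}$.
\end{lemma}

\begin{proof}
By \eqref{quasi}, $\Im F(z)$ has the sign of $\Im z$. So $\psi$ decays at $-\infty$ if $\Im z>0$, and at $+\infty$ if $\Im z<0$. In both cases the identity $(|\psi_1|^2-|\psi_2|^2)'=2\Im z\,|\psi|^2$ gives $|\psi_1|>|\psi_2|$. Thus $s_z$ is well defined, periodic, and continuous in $(x,z)$. The Riccati equation follows from \eqref{zs}. Variation of constants, and the Cauchy--Schwarz inequality on each period, give
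\[
  |s_z(x)|\le2\int_0^\infty e^{-2\eta y}|u(x\mp y)|\,dy\le\frac{\sqrt{M/\eta}}{1-e^{-2\eta}} .
\]
Finally, $\psi_1'/\psi_1=-iz+\bar us_z$, so $\int_\T\bar us_z\,dx+if(z)\in2\pi i\Z$. This quantity is continuous in each half plane and tends to zero as $z\to\pm i\infty$, hence it vanishes. By \eqref{quasi}, $-if(z)=\int k_z\,d\nu$.
\end{proof}

\section{Expanding the Potential}\label{s:exp}

\begin{lemma}\label{l:pick}
For all $z,\zeta\in\C\setminus\R$,
\[
  \sum_{m\ge1}\langle s_z^m,s_\zeta^m\rangle=\int_\R k_z\overline{k_\zeta}\,d\nu .
\]
\end{lemma}

\begin{proof}
By continuity we may assume $z\ne\bar\zeta$. The function $\sigma=s_z\overline{s_\zeta}$ satisfies $|\sigma|<1$ and, by \eqref{ric},
\[
  \sigma'=2i(z-\bar\zeta)\sigma+(\bar us_z+u\overline{s_\zeta})(1-\sigma).
\]
Divide by $1-\sigma$ and integrate over $\T$. The left hand side contributes nothing, because $\log(1-\sigma)$ is periodic. Using \eqref{ric} again,
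\[
  -2i(z-\bar\zeta)\int_\T\frac\sigma{1-\sigma}\,dx
  =\int_\R(k_z+\overline{k_\zeta})\,d\nu
  =-2i(z-\bar\zeta)\int_\R k_z\overline{k_\zeta}\,d\nu .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
For finite linear combinations, Lemma~\ref{l:pick} gives
\[
  \Bigl\|\sum_jc_js_{z_j}\Bigr\|_2^2
  \le\sum_{m\ge1}\Bigl\|\sum_jc_js_{z_j}^m\Bigr\|_2^2
  =\Bigl\|\sum_jc_jk_{z_j}\Bigr\|_{L^2(\nu)}^2 .
\]
The functions $k_z$ span a dense subspace of $L^2(\nu)$. Hence there is a unique linear contraction $S\colon L^2(\nu)\to L^2$ with $Sk_z=s_z$. The second identity in \eqref{ric} says that $S^*u=1$. Since $\nu(\R)=M$,
\[
  \|S1-u\|_2^2=\|S1\|_2^2-2M+M\le0,
\]
and so $S1=u$.

Put $e_n=I_n^{-1/2}S\mathbf 1_{G_n}$ if $I_n>0$, and $e_n=0$ otherwise. By \eqref{action} the functions $I_n^{-1/2}\mathbf 1_{G_n}$ are orthonormal in $L^2(\nu)$, and $\sum_n\mathbf 1_{G_n}=1$ in this space. This proves all claims except the bound for $\|e_n\|_\infty$.

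For $\varepsilon>0$ the function
\[
  \chi_\varepsilon=\frac1\pi\int_{G_n}(k_{\mu+i\varepsilon}-k_{\mu-i\varepsilon})\,d\mu
\]
is the Poisson integral of $\mathbf 1_{G_n}$. It converges to $\mathbf 1_{G_n}$ in $L^2(\nu)$ as $\varepsilon\to0$. Since $|s_z|<1$, we have $|S\chi_\varepsilon|\le2\gamma_n/\pi$. Therefore $|S\mathbf 1_{G_n}|\le2\gamma_n/\pi\le(4/\pi)\sqrt{I_n}$ almost everywhere, by \eqref{vlow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hy}]
Fix $u$. The linear map $c\mapsto\sum c_ne_n$ has norm at most $1$ from $\ell^2$ to $L^2$, and at most $4/\pi$ from $\ell^1$ to $L^\infty$. By the Riesz--Thorin theorem its norm from $\ell^p$ to $L^{p'}$ is at most $c_p$. Taking $c_n=\sqrt{I_n}$ gives (ii). In the same way, the adjoint map $w\mapsto(\langle w,e_n\rangle)_n$ has norm at most $c_p$ from $L^p$ to $\ell^{p'}$. Taking $w=u$ gives (i).
\end{proof}

\section{Differentiating the Actions}\label{s:diff}

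Fix $u\in L^2$ and write the monodromy matrix based at $x$ as
\[
  Y(x+1,x;\lambda)=\begin{pmatrix}\Delta/2-ia&b^*\\b&\Delta/2+ia\end{pmatrix}.
\]
The functions $a,b,b^*$ are periodic in $x$ and entire in $\lambda$. For real $\lambda$ the matrix lies in $SU(1,1)$, so $a$ is real and $b^*=\bar b$. In particular,
\begin{equation}\label{ab}
  |b|^2=a^2+\sinh^2v\qquad\text{on the gaps}.
\end{equation}
The $x$-derivative of the monodromy matrix is its commutator with the coefficient matrix of \eqref{zs}. This and Duhamel's formula give, for real $\lambda$,
\begin{equation}\label{b-ode}
  \partial_xb=2i\lambda b-2iau,\qquad d_u\Delta(w)=2\Re\langle b,w\rangle .
\end{equation}

If $G_n$ is empty, then $I_n$ attains its minimum at $u$, and $d_uI_n=0$. Otherwise write $I_n=\frac i\pi\oint F\,dz$ along a contour around $G_n$, use $d_uF=-d_u\Delta/(2\sin F)$, and shrink the contour to the gap. In both cases,
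\begin{equation}\label{dI}
  |d_uI_n(w)|\le\frac2\pi\int_{G_n}\frac{|\langle b(\cdot,\lambda),w\rangle|}{\sinh v(\lambda)}\,d\lambda .
\end{equation}

Let $\Im z>0$. If $\psi$ solves \eqref{zs} with $\lambda=\bar z$, then $(\bar\psi_2,\bar\psi_1)$ solves it with $\lambda=z$. Hence $Y(x+1,x;z)$ has the eigenvectors $(1,s_z)$ and $(\overline{s_{\bar z}},1)$, with eigenvalues $e^{-iF}$ and $e^{iF}$. Computing its upper left entry from these data, we find
\begin{equation}\label{green}
  g(x,z):=\frac{a(x,z)}{\sin F(z)}=\frac{1+s_z\overline{s_{\bar z}}}{1-s_z\overline{s_{\bar z}}},
  \qquad\text{so}\qquad\Re g>0 .
\end{equation}
For each $x$, the function $g$ extends continuously to the gaps and to the interiors of the bands. On the gaps $|g|=|a|/\sinh v$.

Now fix a number $R\ge1+\|u\|_2$. The \emph{dyadic intervals} are the intervals $J=[j2^mR,(j+1)2^mR)$ with $j\in\Z$ and integer $m\ge0$. Let $z_J$ be the point at height $|J|$ above the midpoint of $J$. Dyadic intervals of length $R$ are called \emph{blocks} and are denoted by $B$. Let $E_B$ be the union of the gaps whose midpoint lies in $B$. Since $\gamma_n\le2\|u\|_2<2R$, the closures of these gaps lie in the concentric interval $3B$ of length $3R$.

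Put $r=R+|u|$, so that $\|r\|_1\le\|r\|_2\le2R$. For $w\in L^2$ and real $\lambda$ define
\[
  q_w(x,\lambda)=\int_{-\infty}^x\exp\Bigl(2i\lambda(x-y)-\int_y^xr\Bigr)w(y)\,dy .
\]
This is the periodic solution of
\begin{equation}\label{q-ode}
  \partial_xq_w=(2i\lambda-r)q_w+w .
\end{equation}
Finally, set
\[
  Q_B^w(x)=\sup_{\lambda\in3B}|q_w(x,\lambda)|,\qquad
  \alpha_B^w=\int_\T rQ_B^w\,dx,\qquad\alpha_B=\alpha_B^u .
\]

\begin{lemma}\label{l:planch}
We have $|q_u|\le1$, and $\sum_B(\alpha_B^w)^2\lesssim\|w\|_2^2$ for all $w\in L^2$.
\end{lemma}

\begin{proof}
The first claim follows from $|u|\le r$. Let $W(x)=\int_{-\infty}^x\exp(-\int_y^xr)|w(y)|^2\,dy$. This function is periodic and $W'=|w|^2-rW$, hence $\int_\T rW\,dx=\|w\|_2^2$. Apply Sobolev's inequality on each interval $3B$, and then Plancherel's theorem in $\lambda$. Since $R(x-y)\le\int_y^xr$, we get
\[
  \sum_BQ_B^w(x)^2\lesssim\frac1R\int_\R\bigl(|q_w|^2+R^2|\partial_\lambda q_w|^2\bigr)\,d\lambda\lesssim\frac{W(x)}R .
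\]
By the Cauchy--Schwarz inequality, $\sum_B(\alpha_B^w)^2\le2R\int_\T r\sum_B(Q_B^w)^2\,dx\lesssim\|w\|_2^2$.
\end{proof}

\begin{lemma}\label{l:transfer}
Let $\Lambda_B=e^{4+6\alpha_B}$. For all $x\in\T$ and $\lambda\in3B$,
\[
  |\partial_\lambda a(x,\lambda)|\le\Lambda_B,\qquad|\partial_\lambda\Delta(\lambda)|\le2\Lambda_B .
\]
Moreover, $\sum_B|E_B|^2\lesssim R^2M$.
\end{lemma}

\begin{proof}
Let $\lambda\in3B$, and let $\psi\neq0$ be a solution of \eqref{zs} with $\psi_2=\bar\psi_1$. Then $s=\psi_2/\psi_1$ has modulus one, solves the Riccati equation in \eqref{ric} with $z=\lambda$, and $(\log|\psi_1|)'=\Re(\bar us)$. By \eqref{q-ode},
\[
  (\bar q_us)'=\bar us+\bar q_u(u-\bar us^2-rs).
\]
Hence $|\int_y^x\bar us|\le2+3\alpha_B$ whenever $0\le x-y\le1$. A matrix in $SU(1,1)$ attains its operator norm on a vector of the form $(c,\bar c)$, so $\|Y(x,y;\lambda)\|\le e^{2+3\alpha_B}$ for such $x,y$. Duhamel's formula now gives $\|\partial_\lambda Y(x+1,x;\lambda)\|\le\Lambda_B$, which proves the first claim.

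If $\alpha_B>1$, then $|E_B|\le3R\alpha_B$. Suppose $\alpha_B\le1$. Since $\Delta$ varies by $4$ across each band, every band contained in $B$ has length at least $2e^{-10}$. So $E_B$ consists of $\lesssim R$ gaps, and $|E_B|^2\lesssim R\sum_{G_n\subset E_B}\gamma_n^2$. Now sum over $B$, using Lemma~\ref{l:planch} and $\sum\gamma_n^2\le4M$.
\end{proof}

In the next two lemmas $x$ is fixed, and we write $g(z)=g(x,z)$.

\begin{lemma}\label{l:weak}
For every block $B$, every dyadic interval $J$, and every $\tau>0$,
\begin{align*}
  \textup{(i)}\quad&|\{\lambda\in E_B:|g(\lambda)|>\tau\}|\lesssim R\,|g(z_B)|/\tau,\\
  \textup{(ii)}\quad&R^2\sum_{B\subset J}|g(z_B)|^2\lesssim|J|^2|g(z_J)|^2 .
\end{align*}
\end{lemma}

\begin{proof}
Since $\Re g>0$, the harmonic function $h=\Re\frac g{g+\tau}$ satisfies $0\le h\le\min(1,|g|/\tau)$, and $h\ge1/2$ wherever $|g|\ge\tau$. It is the Poisson integral of its boundary values. The Poisson kernels $P_z$ satisfy
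\[
  \mathbf 1_{3B}\lesssim RP_{z_B},\qquad R\sum_{B\subset J}P_{z_B}\lesssim|J|P_{z_J},
\]
where the second inequality is checked separately on $3J$ and on its complement. Integrating the first against $h$ gives (i). Integrating the second gives
\[
  \#\{B\subset J:|g(z_B)|\ge\tau\}\lesssim\frac{|J|\,|g(z_J)|}{R\tau} .
\]
So the $j$th largest of the numbers $R|g(z_B)|$, $B\subset J$, is $\lesssim|J||g(z_J)|/j$. This implies (ii).
\end{proof}

\begin{lemma}\label{l:log}
For every block $B$,
\[
  \int_{E_B}(1+|g|)\,d\lambda\lesssim|E_B|+R\,\alpha_B\,|g(z_B)| .
\]
\end{lemma}

\begin{proof}
Let $G_n\subset E_B$ be nonempty. In the interiors of the two adjacent bands, $g=a/\sin F$ is real and nonnegative, while $\sin F$ takes opposite signs. So $a$ has a zero in the closure of $G_n$, and $|a|\le\Lambda_B\gamma_n$ on $G_n$ by Lemma~\ref{l:transfer}. If $\delta$ is the distance from $\lambda\in G_n$ to the nearer endpoint, then \eqref{vlow} gives $|g(\lambda)|\le\Lambda_B\sqrt{2\gamma_n/\delta}$.

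Together with Lemma~\ref{l:weak}~(i), this yields three bounds for the distribution function $D(\tau)=|\{\lambda\in E_B:|g|>\tau\}|$:
\[
  D(\tau)\le|E_B|,\qquad D(\tau)\lesssim\frac{R|g(z_B)|}\tau,\qquad D(\tau)\le\frac{4\Lambda_B^2|E_B|}{\tau^2} .
\]
If $\alpha_B\le1$, the first and the third give $\int_0^\infty D\,d\tau\lesssim|E_B|$. If $\alpha_B>1$, use the three bounds on $(0,1)$, $(1,\Lambda_B^2)$ and $(\Lambda_B^2,\infty)$ respectively, and note that $\log\Lambda_B^2\le20\alpha_B$.
\end{proof}

It remains to control the set where $g(x,z_B)$ is large. For a dyadic interval $J$ put
\[
  X_J=\{x\in\T:|s_{z_J}(x)|>1/2\}.
\]
By \eqref{green}, $|g(x,z_J)|\le3$ for $x\notin X_J$. By Lemma~\ref{l:schur}, $X_J$ is empty if $|J|\ge16M$.

\begin{lemma}\label{l:square}
The function $\Gamma(x)=R\bigl(\sum_B\mathbf 1_{X_B}(x)|g(x,z_B)|^2\bigr)^{1/2}$ satisfies
\[
  \|\Gamma\|_2^2\lesssim M\log(2+M).
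\]
\end{lemma}

\begin{proof}
Fix $x$. Every block $B$ with $x\in X_B$ lies in a maximal dyadic interval $J$ with $x\in X_J$. The parent $J'$ of such a $J$ satisfies $|g(x,z_{J'})|\le3$. Lemma~\ref{l:weak}~(ii), applied to $J'$, gives $R^2\sum_{B\subset J}|g(x,z_B)|^2\lesssim|J|^2$. Hence $\Gamma^2\lesssim\sum_J|J|^2\mathbf 1_{X_J}$.

By Lemma~\ref{l:pick} with $z=\zeta=z_J$,
\[
  |X_J|\le4\|s_{z_J}\|_2^2\le\int_\R\frac{d\nu(\lambda)}{|\lambda-z_J|^2} .
\]
The sum of $|J|^2/|\lambda-z_J|^2$ over the dyadic intervals of a given length is bounded by an absolute constant. So each length contributes $\lesssim M$ to $\|\Gamma\|_2^2$. Only lengths between $1$ and $16M$ contribute.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:diff}]
By \eqref{b-ode} and \eqref{q-ode}, $\partial_x(\bar q_wb)=\bar wb-\bar q_w(rb+2iau)$. Integrate over $\T$. On the gaps \eqref{ab} gives $|a|\le|b|\le(1+|g|)\sinh v$, so for $\lambda\in E_B$,
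\[
  \frac{|\langle b,w\rangle|}{\sinh v}\le3\int_\T rQ_B^w\,\bigl(1+|g(x,\lambda)|\bigr)\,dx .
\]
Insert this into \eqref{dI} and apply Lemma~\ref{l:log} for each $x$:
\[
  \sum_n|d_uI_n(w)|\lesssim\sum_B\alpha_B^w|E_B|+R\sum_B\alpha_B\int_\T rQ_B^w|g(x,z_B)|\,dx .
\]
The part of the last integral over $\T\setminus X_B$ is at most $3\alpha_B^w$. By Lemmas~\ref{l:planch} and~\ref{l:transfer} we obtain
\begin{equation}\label{final}
  \sum_n|d_uI_n(w)|\lesssim R\|u\|_2\|w\|_2+R\sum_B\alpha_B\int_{X_B}rQ_B^w|g(x,z_B)|\,dx .
\end{equation}
For $R=16(1+M)$ all sets $X_B$ are empty, which proves (ii).

For (i) take $w=u$ and $R=1+\sqrt M$. Since $Q_B^u\le1$, the last term in \eqref{final} is at most
\[
  \Bigl(\sum_B\alpha_B^2\Bigr)^{1/2}\|r\|_2\,\|\Gamma\|_2\lesssim RM\log^{1/2}(2+M),
\]
by Lemmas~\ref{l:planch} and~\ref{l:square}.
\end{proof}

\section{Estimating the Space-Time Norm}\label{s:zyg}

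\begin{lemma}\label{l:euler}
For all $u\in L^2$,
\[
  \sum_n\bigl|\tfrac12d_uI_n(u)-I_n(u)\bigr|\lesssim M^{3/2}\log^{1/2}(1+M).
\]
\end{lemma}

\begin{proof}
The map $I\colon L^2\to\ell^1$ is real analytic and vanishes at zero. It is even, because $\psi_2\mapsto-\psi_2$ turns the system \eqref{zs} for $u$ into the one for $-u$. So near zero $I=\sum_{j\ge1}I^{(2j)}$, where $I^{(2j)}$ is homogeneous of degree $2j$ and $\|I^{(2j)}(u)\|_{\ell^1}\le(CM)^j$. Consequently,
\[
  \tfrac12d_uI(u)-I(u)=\sum_{j\ge2}(j-1)I^{(2j)}(u)
\]
has norm $\lesssim M^2$ when $M$ is below some absolute constant $M_0>0$. This is the claim for $M\le M_0$. For $M\ge M_0$ it follows from Theorem~\ref{t:diff}~(i) and \eqref{parseval}.
\end{proof}

\begin{proposition}\label{p:gen}
The estimate \eqref{main} holds for every finite gap solution, with
\begin{equation}\label{kappa}
  \kappa=\sum_n\omega_nI_n-H .
\end{equation}
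\end{proposition}

\begin{proof}
Let $N$ be the finite set of indices with $I_n>0$, and let $\Psi$ be the restriction of $\Omega^{-1}$ to $\C^N\subset\ell^2$. Since $\Omega$ is symplectic, the $1$-form
\[
  \Im\langle\Psi(\xi),d\Psi(\xi)\rangle-\Im\langle\xi,d\xi\rangle
\]
is closed on $\C^N$. It is therefore the differential of a smooth function $\Sigma$.

Write $\xi_n=\sqrt{I_n}\,e^{-i\theta_n}$. Along the solution $\partial_t\theta_n=\omega_n$, and \eqref{nls} gives
\[
  \Im\langle u,\partial_tu\rangle=\int_\T\bigl(|\partial_xu|^2+2|u|^4\bigr)\,dx=H+\int_\T|u|^4\,dx .
\]
Since $\Im\langle\xi,d\xi\rangle=\sum I_n\,d\theta_n$, it follows that
\begin{equation}\label{sigma}
  \int_0^T\!\!\int_\T|u|^4\,dx\,dt-\kappa T=\Sigma\bigl(\Omega(u(T))\bigr)-\Sigma\bigl(\Omega(u(0))\bigr).
\end{equation}

On the other hand, $\partial_{\theta_n}\Psi$ is the Hamiltonian vector field $-i\nabla I_n$, where the gradient is defined by $d_wI_n=2\Re\langle\cdot,\nabla I_n(w)\rangle$. At $w=\Psi(\xi)$ we thus have
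\[
  \partial_{\theta_n}\Sigma=\Im\langle w,-i\nabla I_n(w)\rangle-I_n=\tfrac12d_wI_n(w)-I_n(w).
\]
Join $\Omega(u(0))$ to $\Omega(u(T))$ by a path along which the actions are constant and each $\theta_n$ varies linearly, by at most $\pi$. All potentials on this path have mass $M$. By Lemma~\ref{l:euler}, the right hand side of \eqref{sigma} has modulus $\lesssim M^{3/2}\log^{1/2}(1+M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zyg}]
For a finite gap solution, Proposition~\ref{p:gen} shows that $\kappa$ is the time average of $\int_\T|u|^4\,dx$. Hence $\kappa\ge M^2$. The bound $\kappa\le2M^2$ is Lemma~\ref{l:kappa} below.

For a general solution $u$, let $u_j$ be the finite gap solution whose initial Birkhoff coordinates agree with those of $u(0)$ for $|n|\le j$ and vanish otherwise. Then $u_j(0)\to u(0)$ in $L^2$, so $u_j\to u$ in $L^4([0,T]\times\T)$ for every $T$. The corresponding numbers $\kappa_j$ are bounded and depend only on the actions of $u$. Each limit point $\kappa$ of this sequence lies in $[M^2,2M^2]$ and satisfies \eqref{main} for all $T$. Since \eqref{main} determines $\kappa$, the proof is complete.
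\end{proof}

\appendix

\section{The mean potential energy}\label{a:kappa}

\begin{lemma}\label{l:kappa}
For every finite gap potential $u$, the number \eqref{kappa} satisfies $\kappa\le2M^2$.
\end{lemma}

\begin{proof}
Consider the family $\Omega^{-1}(\sqrt{1+\varepsilon}\,\Omega(u))$, whose actions are $(1+\varepsilon)I_n$. A dot denotes the derivative at $\varepsilon=0$, and a prime the derivative in the spectral parameter. The endpoints of the nonempty gaps are simple zeros of $\Delta^2-4$. They depend analytically on $\varepsilon$, and $v$ vanishes there like a square root, so we may differentiate \eqref{action}, \eqref{quasi} and \eqref{ham} under the integral sign. This gives $\int_{G_n}\dot v=\int_{G_n}v$ and
\begin{equation}\label{kappa2}
  \kappa=\dot H-H=2M^2-\frac8\pi\int_\R\bigl(v^2\dot v-\tfrac13v^3\bigr)\,d\lambda .
\end{equation}

Let $\phi=\dot f-fF'$. This function is analytic off the closures of the nonempty gaps, is real on the rest of $\R$, and has at most inverse square root singularities at the endpoints. Both $f$ and $\dot f$ equal $-M/(2z)+O(z^{-2})$ at infinity, so $\phi=O(z^{-2})$. A primitive $\Phi$ of $\phi$ in the upper half plane is thus bounded and continuous up to $\R$.

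On the upper side of $G_n$ we have $f=\pi n-\lambda+iv$, and hence
\[
  \phi=vv'+i\bigl(\dot v-(\pi n-\lambda)v'\bigr).
\]
So $\Re\Phi-v^2/2$ is constant on $G_n$. An integration by parts gives $\int_{G_n}\Im\phi=\int_{G_n}(\dot v-v)=0$, so these constants drop out of Green's formula:
\begin{align*}
  0\le\iint_{\Im z>0}|\phi|^2
  &=\int_\R\Re\Phi\,\Im\phi\,d\lambda
   =\frac12\sum_n\int_{G_n}v^2\bigl(\dot v-(\pi n-\lambda)v'\bigr)\,d\lambda\\
  &=\frac12\int_\R\bigl(v^2\dot v-\tfrac13v^3\bigr)\,d\lambda .
\end{align*}
Together with \eqref{kappa2} this proves the lemma.
\end{proof}

\section{Examples}\label{a:ex}

\emph{The exponent $3/2$.} Fix a smooth real function $\varphi$ with $\int_\T\varphi^2=1$ and $K=\int_\T\varphi^4\ge16$. Let $u(0)=\sqrt M\varphi$ with $M\ge1$. Conservation of $H$ gives $\|\partial_xu(t)\|_2\le C_\varphi M$. Since $\partial_t|u|^2=-2\partial_x\Im(\bar u\partial_xu)$,
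\[
  \Bigl|\frac d{dt}\int_\T\varphi^2|u|^2\,dx\Bigr|\le C'_\varphi M^{3/2}.
\]
Thus $\int\varphi^2|u|^2\ge KM/2$ for $0\le t\le T=c_\varphi M^{-1/2}$, with some $c_\varphi>0$. For these times the Cauchy--Schwarz inequality gives $\int|u|^4\ge KM^2/4\ge4M^2$. So the left hand side of \eqref{main} is at least $2c_\varphi M^{3/2}$.

\emph{The bounds for $\kappa$.} Plane waves have $\kappa=M^2$. Next let $u(0)=\varepsilon\varphi$ with $\varphi$ smooth and $\|\varphi\|_2=1$. As $\varepsilon\to0$, the function $u/\varepsilon$ converges to $e^{it\partial_x^2}\varphi$ uniformly on bounded time intervals. The space-time mean of $|e^{it\partial_x^2}\varphi|^4$ is $2-\sum|\hat\varphi(n)|^4$. Since the error in \eqref{main} is $O(M^2)$ uniformly in $T$, the ratio $\kappa/M^2$ converges to this value, which can be arbitrarily close to $2$.

\emph{The focusing equation.} Let $\operatorname{dn}(\cdot,k)$ be the Jacobi function of modulus $k$, and let $A$ be its real period. Then $u=A\operatorname{dn}(Ax,k)\,e^{iA^2(2-k^2)t}$ solves $i\partial_tu=-\partial_x^2u-2|u|^2u$ on $\T$. As $k\to1$ we have $A\to\infty$, $M\sim2A$, and $\int_\T|u|^4\sim4A^3/3\sim M^3/6$. So Theorem~\ref{t:zyg} fails for the focusing sign.

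\bigskip
\footnotesize
\noindent\textit{MSC 2020:} 35Q55, secondary 37K10, 34L40, 42A16.\par
\noindent\textit{Keywords:} Strichartz estimate, Hausdorff--Young inequality, Birkhoff map, Zakharov--Shabat system.

\end{document}
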